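\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\C{\mathcal{C}}
\def\ep{\epsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[3D anisotropic wave systems]{Global solutions and blow-up for 3D anisotropic wave systems with arbitrary light cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quasilinear systems in three space dimensions in which each component has its own constant coefficient anisotropic wave operator. The light cones may be disjoint, cross, or touch. For small, rapidly decreasing data we prove global existence, decay at the rate $t^{-1}$ and scattering, provided that the quadratic terms vanish on an explicit resonant set. The previous quadratic result, due to X.~Wang, treats mixed semilinear interactions of two waves whose cones are nested and touch in one direction.

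We also show that the null condition cannot be dropped. The system $\Box_1u_1=\Box_2u_2=\p_tu_1\p_tu_2$ has global solutions for all small data if and only if its two cones are nowhere tangent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and the problem set-up}
Light in an anisotropic crystal travels on more than one cone. The simplest nonlinear model with this geometry is a system of wave equations with one metric for each component. For a single metric, the basic criterion for small data global existence in three dimensions is the null condition. We ask what takes its place when the metrics are arbitrary.

Let $A_1,\dots,A_M$ be positive definite symmetric $3\times3$ matrices. Put $\Box_a=\p_t^2-\nabla\cdot A_a\nabla$ and $\p=(\p_t,\nabla)$. We consider real solutions of
\be\label{sys}
\Box_au_a=\mathcal N_a:=\sum_{b=1}^M\sum_{i,j=0}^3h^{ij}_{ab}(\p u)\,\p_i\p_ju_b+F_a(\p u),\qquad (u,\p_tu)|_{t=0}=(f^0,f^1).
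\ee
Here $h,F$ are smooth, $h(0)=0$, $F(\p u)=O(|\p u|^2)$, and $h^{ij}_{ab}=h^{ji}_{ab}=h^{ij}_{ba}$. Write $X=(t,x)$, $\zeta=(\tau,\xi)$ and $\zeta\cdot X=\tau t+\xi\cdot x$. The quadratic part of $\mathcal N_a$ is $\sum_{b,c}B^a_{bc}(u_b,u_c)$, where the bilinear operators are normalized by $B^a_{bc}(\phi,\psi)=B^a_{cb}(\psi,\phi)$. Their symbols are defined by
\[
B^a_{bc}(e^{i\zeta'\cdot X},e^{i\zeta''\cdot X})=q^a_{bc}(\zeta',\zeta'')\,e^{i(\zeta'+\zeta'')\cdot X}.
\]

The geometry is described by
\[
\Lambda_a(\xi)^2=\xi\cdot A_a\xi,\qquad g_a(\zeta)=\tau^2-\Lambda_a(\xi)^2,\qquad \C_a=\{\zeta\ne0:g_a(\zeta)=0\},
\]
\[
|z|_a^2=z\cdot A_a^{-1}z,\qquad \Sigma_a=\{|z|_a=1\},\qquad \ell_\zeta(z)=\tau+\xi\cdot z,\qquad \Pi_\zeta=\{z\in\R^3:\ell_\zeta(z)=0\}.
\]
The ellipsoid $\Sigma_a$ is the section $t=1$ of the light cone of $\Box_a$. A covector $\zeta\in\C_a$ has group velocity $v_a(\zeta)=-A_a\xi/\tau\in\Sigma_a$, and $\Pi_\zeta$ is the tangent plane of $\Sigma_a$ at that point.

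Let $\mathcal R^a_{bc}$ be the set of pairs $(\zeta',\zeta'')\in\C_b\times\C_c$ such that
\be\label{res}
\zeta:=\zeta'+\zeta''\in\C_a,\qquad v_b(\zeta')=v_c(\zeta''),\qquad \Pi_\zeta\cap\Sigma_b=\Pi_\zeta\cap\Sigma_c .
\ee
Our \emph{null condition} is
\be\label{null}
q^a_{bc}=0\ \text{ on }\ \mathcal R^a_{bc}\qquad\text{for all }a,b,c.
\ee
The first two conditions in \eqref{res} define a space-time resonance. The third discards those that turn out to be harmless.

\begin{lemma}\label{geom}
Suppose that $(\zeta',\zeta'')\in\C_b\times\C_c$ satisfies the first two conditions in \eqref{res}.
\begin{enumerate}
\item[(i)] If $\zeta',\zeta''$ are parallel, then the third condition holds, $\zeta\in\C_a\cap\C_b$, and $A_b\xi=A_c\xi$.
\item[(ii)] If they are not parallel, then $A_a,A_b,A_c$ are distinct and both sections in \eqref{res} are ellipses. If these coincide, then $A_b^{-1}A_c$ has a multiple eigenvalue.
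\end{enumerate}
In both cases the third condition follows from $\Pi_\zeta\cap\Sigma_b\subset\Sigma_c$.
\end{lemma}
\begin{proof}
The common velocity $v$ lies on $\Pi_{\zeta'}$ and $\Pi_{\zeta''}$, hence on $\Pi_\zeta$. In case (i) the three planes coincide and both sections equal $\{v\}$. The other assertions in (i) follow from the formula for the velocity.

If $\Pi_\zeta$ is tangent to $\Sigma_b$, it is tangent at $v$, so $\zeta$ is parallel to $\zeta'$. The same holds with $c$ and $\zeta''$. Thus in case (ii) both sections are ellipses and $A_a\ne A_b,A_c$. Also $A_b\ne A_c$, since otherwise $\Pi_{\zeta'}=\Pi_{\zeta''}$. If the ellipses coincide, then $\zeta\cdot X$ divides the form $(t^2-|x|_c^2)-s(t^2-|x|_b^2)$ for some $s$. Since $\tau\neq0$ and $A_b\ne A_c$, we have $s\ne1$. The form has rank at most two, so $A_c^{-1}-sA_b^{-1}$ has rank at most one.
\end{proof}

For two metrics $A_1\ne A_2$, condition \eqref{null} therefore involves only parallel pairs, and it reads as follows.
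\begin{enumerate}
\item[(a)] Terms quadratic in $u_a$ in the equation for $u_a$ satisfy the classical null condition.
\item[(b)] The symbols of mixed terms vanish on the null covectors with $\xi\in\ker(A_1-A_2)$, that is, where the light cones are tangent.
\item[(c)] The symbols of terms quadratic in $u_b$ in the equation for $u_a$, $a\neq b$, vanish on $\C_1\cap\C_2$.
\end{enumerate}
For any number of waves with generic matrices, the terms with $b\ne c$ are unrestricted.

\subsection{Previous results}
For one metric, John \cite{J81} showed that quadratic terms can cause blow-up for small data. Klainerman \cite{K86} and Christodoulou \cite{Ch} proved global existence under the null condition. Isotropic systems with several speeds, $A_a=c_a^2I$, were treated by Yokoyama \cite{Y} and by Sideris and Tu \cite{ST}; see also \cite{KS}. These works rely on rotations, which do not commute with a general system \eqref{sys}. Pusateri and Shatah \cite{PS} interpreted the null condition for one metric through the space-time resonances of Germain, Masmoudi and Shatah \cite{GMS}.

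Decay for the equations of crystal optics was studied by Liess \cite{Li}. Anderson \cite{A} proved global stability for a cubic system in two dimensions with transversal cones. Klainerman and Wang \cite{KW} derived decay estimates from the scaling vector field $S=t\p_t+x\cdot\nabla$ alone, and obtained global existence for three-dimensional anisotropic systems with cubic semilinear terms.

The only quadratic result known to us is that of Wang \cite{W}. There $A_1=I$ and $A_2=\operatorname{diag}(1,c_1^2,c_2^2)$, with $c_1,c_2$ both larger or both smaller than $1$. The nonlinearities are $\p_tu_1\p_tu_2-\p_1u_1\p_1u_2$ plus mixed terms in which both derivatives are in the directions $x_2,x_3$. Self-interactions are excluded, and the case of equal speeds in two directions is proposed as a further problem.

\subsection{The main results}
We write $\Gamma$ for any of the fields $\p_t,\p_1,\p_2,\p_3,S$. Inside a norm or an absolute value, $\Gamma^{\le k}$ indicates a sum over all products of at most $k$ of them.

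\begin{theorem}\label{main}
Let $A_1,\dots,A_M$ be arbitrary and assume \eqref{null}. There are an integer $N$ and constants $\gamma,\ep_*,C>0$ with the following property. If $f^0,f^1$ are Schwartz functions and
\be\label{data}
\ep_0:=\sum_{|\alpha|\le 2N}\big\|\langle x\rangle^{2N+24}\nabla^\alpha(f^0,f^1)\big\|_{L^2}\le\ep_*,
\ee
then \eqref{sys} has a unique global smooth solution, and for $t\ge0$
\be\label{conc}
\langle t\rangle\|\p\Gamma^{\le N}u(t)\|_{L^\infty}+\langle t\rangle^{-C\ep_0}\|\p\Gamma^{\le 2N-1}u(t)\|_{L^2}\le C\ep_0 .
\ee
Moreover, there are solutions of $\Box_au_a^\infty=0$ with $\|\p(u_a-u_a^\infty)(t)\|_{H^N}\le C\ep_0\langle t\rangle^{-\gamma/2}$.
\end{theorem}

The next two theorems describe what can happen when \eqref{null} fails.

\begin{theorem}\label{blow}
The system
\be\label{model}
\Box_1u_1=\p_tu_1\p_tu_2,\qquad \Box_2u_2=\p_tu_1\p_tu_2
\ee
has global smooth solutions for all sufficiently small Schwartz data if and only if $\det(A_1-A_2)\ne0$. If the determinant vanishes, there are $z_j\downarrow0$ and data of size $O(z_j)$ in every Schwartz seminorm whose solutions blow up before time $e^{C/z_j}$.
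\end{theorem}

\begin{theorem}\label{loss}
Let $Q$ be a bilinear form on $\R^4$. Suppose that $Q(\zeta,\zeta)\neq0$ for some $\zeta\in\C_1\cap\C_3$ with $A_1\xi=A_2\xi$. Then
\[
\Box_1u_1=\Box_2u_2=0,\qquad\Box_3u_3=Q(\p u_1,\p u_2)
\]
has solutions with arbitrarily small Schwartz data and $\sup_{t>0} t\|\p_tu_3(t)\|_{L^\infty}=\infty$.
\end{theorem}

The matrices in Theorem \ref{loss} need not be distinct. So, for a single semilinear interaction of this kind involving at most two metrics, \eqref{null} is necessary and sufficient for the decay in \eqref{conc}.

\begin{remark}
In the setting of \cite{W}, Theorem \ref{main} allows all $c_1,c_2>0$, including $c_1<1<c_2$ and $c_1=1$. If $c_1,c_2\ne1$, a mixed term $Q(\p u_1,\p u_2)$ needs only $Q(\zeta,\zeta)=0$ at $\zeta=(1,\pm1,0,0)$. For example, $\p_tu_1\p_2u_2$ is allowed. So are self-interactions satisfying (a) and (c), quasilinear terms, and arbitrary cubic terms. For $A_a=c_a^2I$ we recover global existence under the usual multiple speed null condition.
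\end{remark}

\begin{remark}
In two respects \cite{W} is more general. It needs only the weight $\langle x\rangle^{1+\alpha}$ on the data, together with a bound on their Fourier transform, and it allows zero order Fourier multipliers in the transversal terms. We do not recover these features. Our $N$ and $\gamma$ depend on a \L ojasiewicz exponent and are not explicit.
\end{remark}

\begin{remark}
We do not obtain a complete classification. We prove blow-up only for \eqref{model}. We leave open the case in which just one of two coupled equations violates (b), which is an analogue of the weak null condition \cite{LR}. We also do not prove that the condition at non-parallel pairs is necessary.
\end{remark}

\subsection{Main ideas of proof and the plan of this paper}\leavevmode

\emph{Step (i): decay.} We bound the space-time Fourier transform of the part of $\Box_au_a$ at times $t\simeq T$ by $T^{-\gamma}$ near $\C_a$. Such a bound, with two scaling derivatives, gives $t^{-1}$ decay. The underlying linear mechanism is due to Klainerman and Wang \cite[Theorem 1.2]{KW}. Lost derivatives are recovered by interpolation with the energy, as in \cite{A}.

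\emph{Step (ii): a critical bilinear bound.} Regularity under $S$ shows that the Fourier transform of a product at $\zeta$ sees only a neighborhood of the hyperplane $\zeta\cdot X=0$. We prove an $L^2$ estimate on such hyperplanes that loses only a logarithm. It is related to the bounds for convolutions of cone measures in \cite{FK}. It controls the product of two waves that were both emitted after time $T^{2/3}$, because each of them is already small.

\emph{Step (iii): a gain for early waves.} A wave emitted before time $T^{2/3}$ reaches the hyperplane only if its velocity is close to $\Pi_\zeta$. This restriction gains a power of $T$ except near $\mathcal R^a_{bc}$, where the null condition applies. Any power suffices, so we need no case analysis of how the cones meet.

\emph{Step (iv): blow-up.} In a half-space we solve \eqref{model} by a series in $e^t$ with positive coefficients. We then show that its radius of convergence tends to zero along the tangent ray.

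Section \ref{s2} sets up the bootstrap argument and deduces Theorem \ref{main} from two propositions. These are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} contains the proofs of Theorems \ref{blow} and \ref{loss}.

\section{The bootstrap argument}\label{s2}

\subsection{Notation}
The Fourier transform is $\hat f(\zeta)=\int e^{-i\zeta\cdot X}f\,dX$. Recall that $\Box_aS=(S+2)\Box_a$, $[\p,S]=\p$ and $\widehat{Sf}=-(\zeta\cdot\p_\zeta+4)\hat f$. Fix a smooth nonincreasing $\vartheta$ with $\vartheta=1$ on $(-\infty,1]$ and $\vartheta=0$ on $[2,\infty)$. Let $\chi_m(t)=\vartheta(2^{-m}t)-\vartheta(2^{1-m}t)$ for $m\ge0$. Put
\[
\nu_a^\pm(\xi)=(1,\pm\xi/\Lambda_a(\xi))\in\C_a,\qquad v_a^\pm(\xi)=v_a(\nu_a^\pm(\xi))=\mp\nabla\Lambda_a(\xi).
\]
In the polar coordinates $r=\Lambda_a(\xi)$, $z=v_a^\pm(\xi)$ we have $d\xi\simeq r^2dr\,dz$, where $dz$ is area on $\Sigma_a$. Archimedes' theorem on spherical zones gives
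\be\label{arch}
|\{z\in\Sigma_a:|\ell_\zeta(z)|\le s\}|\lesssim s/|\zeta|.
\ee
(If $|\xi|\ll|\tau|$, the set is empty unless $s\gtrsim|\zeta|$.)

A constant $\beta\in(0,1/100]$, depending only on the system, is fixed in Section \ref{s4}. We set
\[
\gamma=\beta/8,\qquad\delta=\gamma/100,\qquad N=\lceil100/\delta\rceil .
\]

\subsection{The bootstrap assumption}
Since we use Fourier transforms in time, we work with the truncated system
\be\label{trunc}
\Box_au_a=\vartheta(t/R)\,\mathcal N_a,\qquad R\ge2,
\ee
with data of size at most $\ep_0$. All estimates will be uniform in $R$. Define
\[
G_{a,m}=\chi_m(t)\,\Box_a\big((1-\vartheta(t))u_a\big),\qquad \mathcal U_{a,m}=\big\{\zeta:\ \big||\tau|-\Lambda_a(\xi)\big|\le2^{-m/10}\big\}.
\]
Then $G_{a,m}=\chi_m\vartheta(t/R)\mathcal N_a$ for $m\ge2$, and only finitely many $G_{a,m}$ are nonzero. We assume
\begin{align}
\sup_{0\le t\le2R}\langle t\rangle\|\p\Gamma^{\le N}u(t)\|_{L^\infty}&\le\ep_1,\label{B1}\\
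\sup_{a,m}\ \sup_{\zeta\in\mathcal U_{a,m}}2^{\gamma m}|\xi|^{5/4}\big|\widehat{\Gamma^{\le N}G_{a,m}}(\zeta)\big|&\le\ep_1,\label{B2}
\end{align}
where $\ep_1=C_1\ep_0$ and $C_1$ is large. Implicit constants do not depend on $C_1$. We choose $\ep_*$ last, so that $\ep_1^2\le\ep_0$ and $\ep_1\ll\delta$.

\begin{proposition}\label{energy}
Under \eqref{B1},
\begin{align}
\|\p\Gamma^{\le2N-1}u(t)\|_{L^2}&\lesssim\ep_0\langle t\rangle^{C\ep_1},\label{E1}\\
\|\langle2^{-m}x\rangle^{24}\,\Gamma^{\le2N-2}G_{a,m}(t)\|_{L^2}&\lesssim\ep_02^{-m+\delta m},\label{E2}\\
\|\Gamma^{\le N}G_{a,m}(t)\|_{W^{1,\infty}}&\lesssim\ep_02^{-3m/2+\delta m}.\label{E3}
\end{align}
\end{proposition}

\begin{proposition}\label{fourier}
Under \eqref{B1} and \eqref{B2}, the left side of \eqref{B2} is $O(\ep_0)$.
\end{proposition}

By \eqref{E2}, $\|\Gamma^{\le2N-2}G_{a,m}\|_{L^1_{t,x}}\lesssim\ep_02^{2m}$. Hence, for all $\zeta$,
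\be\label{crude}
|\xi|^{5/4}\big|\widehat{\Gamma^{\le2N-4}G_{a,m}}(\zeta)\big|\lesssim\ep_02^{2m}.
\ee
We claim that if \eqref{B2} holds with some $\ep\ge\ep_0$ in place of $\ep_1$, then
\be\label{interp}
|\xi|^{5/4}\big|\widehat{\Gamma^{\le N+4}G_{a,m}}(\zeta)\big|\lesssim\ep\,2^{-(\gamma-\delta)m}\qquad\text{on }\mathcal U_{a,m}.
\ee
Indeed, let $\omega(s)=|\xi|^{5/4}\hat G_{a,m}(e^s\zeta)$ for $s\in[-1,0]$, and note that $e^s\zeta\in\mathcal U_{a,m}$. A bound $M_k$ at order $k$ is equivalent to $\langle\zeta\rangle^{k-j}\|\omega^{(j)}\|_\infty\lesssim M_k$ for all $j\le k$. We have this with $M_N=\ep2^{-\gamma m}$ and $M_{2N-4}=\ep2^{2m}$. Let $\theta=4/(N-4)$. For $j\le N$, a weighted geometric mean gives the bound at order $N+4$ with constant $M_N^{1-\theta}M_{2N-4}^\theta$. For $N<j\le N+4$, first bound $\omega^{(j)}$ by the Landau--Kolmogorov inequality between $\omega^{(N)}$ and $\omega^{(2N-4)}$. A geometric mean with the bound at order $2N-4$ then gives the same constant. Since $(2+\gamma)\theta\le\delta$, the claim follows.

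\subsection{$L^\infty$ decay under the bootstrap assumption}

\begin{lemma}\label{scaling}
Whenever $S^{\le2}f$, respectively $\widehat{S^{\le2}f}$, is integrable,
\[
|\hat f(\zeta)|\lesssim\int\langle\zeta\cdot X\rangle^{-2}|S^{\le2}f|\,dX,\qquad |f(X)|\lesssim\int\langle\zeta\cdot X\rangle^{-2}|\widehat{S^{\le2}f}|\,d\zeta .
\]
\end{lemma}
\begin{proof}
Use $e^{-i\zeta\cdot X}=(1-i\zeta\cdot X)^{-1}(1+S)e^{-i\zeta\cdot X}$ and integrate by parts twice. On functions of $s=\zeta\cdot X$ the field $S$ acts as $s\p_s$, which preserves the decay of the rational coefficients. For the second inequality exchange $X$ and $\zeta$.
\end{proof}

From now on $T=2^m$ is large, $I=[T/2,2T]$ and $\kappa=T^{-1/10}$. For $\lambda>0$ and $\rho\ge T^{-1}$ let
\[
\mu^{a,\pm}_{\lambda,\rho}(\zeta)=\rho^{-1}\mathbf 1\{\lambda\le|\xi|\le2\lambda,\ |\tau\mp\Lambda_a(\xi)|\le\rho\}.
\]
We call a function $\phi$ on $\R^{1+3}$ an \emph{$(a,\pm)$-wave of size $K$} if
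\be\label{wave}
|\widehat{S^{\le2}\phi}|\le K\sum_{\lambda,\rho}\lambda^{-5/4}\langle\lambda\rangle^{-2}\,w_\rho\,\mu^{a,\pm}_{\lambda,\rho}
\ee
for some $w_\rho\ge0$ with $\sum w_\rho\le1$. Here $\lambda$ and $\rho\in[T^{-1},\kappa]$ are dyadic. A multiplier $\mathfrak b(\xi)$ with $(\xi\cdot\nabla_\xi)^{\le2}\mathfrak b$ bounded changes the size by at most a constant factor. This includes all bounded multipliers that are homogeneous of degree zero.

\begin{lemma}\label{decay}
A wave of size $K$ satisfies $|\phi(t,x)|\lesssim K/t$ for $t>0$.
\end{lemma}
\begin{proof}
We may take $A_a=I$. For every $\sigma\in\R$,
\[
\int_{|\xi|\simeq\lambda}\langle x\cdot\xi\pm t|\xi|+t\sigma\rangle^{-2}d\xi\lesssim\lambda^2/t .
\]
If $|x|\ge t/2$, this follows by integrating first over spheres, on which $x\cdot\xi$ is uniformly distributed. Otherwise integrate first along rays. Now apply Lemma \ref{scaling} and sum $\lambda^{3/4}\langle\lambda\rangle^{-2}$.
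\end{proof}

The next lemma splits the solution into an early wave, a late wave and a remainder.

\begin{lemma}\label{split}
Assume \eqref{B1}, and assume \eqref{B2} with $\ep\ge\ep_0$ in place of $\ep_1$. For $|\alpha|\le N$ and $t\in I$,
\[
\p\Gamma^\alpha u_a=\sum_\pm\nu_a^\pm(D)\big(\phi_{\rm e}^\pm+\phi_{\rm l}^\pm\big)+\mathcal E,
\]
where $\phi^\pm_{\rm e}$ and $\phi_{\rm l}^\pm$ are $(a,\pm)$-waves of sizes $O(\ep)$ and $O(\ep T^{-2(\gamma-\delta)/3})$, and
\be\label{rem}
\|\Gamma^{\le3}\mathcal E\|_{L^2_{t,x}}\lesssim\ep_0T^{-1/3},\qquad\|\mathcal E\|_{L^\infty_{t,x}}\lesssim\ep_0T^{-5/4}.
\ee
Moreover,
\be\label{early}
\phi^\pm_{\rm e}(t)=\sum_{n\le2m/3}\int k(t-t')\,e^{\pm i(t-t')\Lambda_a(D)}H_n(t')\,dt',
\ee
where $(s\p_s)^{\le2}k$ is bounded and $H_n$ is a linear combination of the $\Gamma^{\le N}G_{a,n}$.
\end{lemma}
\begin{proof}
We have $\Box_a\Gamma^\alpha((1-\vartheta)u_a)=\sum_nH_n$ with $H_n$ as stated. Let
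\[
W(s)=\big(\cos s\Lambda_a,\ \nabla\Lambda_a^{-1}\sin s\Lambda_a\big)=\tfrac12\sum_\pm\nu_a^\pm(D)e^{\pm is\Lambda_a}.
\]
This operator is bounded on $L^2$, and $\|W(s)H\|_{L^\infty}\lesssim\langle s\rangle\|H\|_{W^{1,\infty}}$ by Kirchhoff's formula. For $t\in I$, Duhamel's formula reads
\be\label{duh}
\p\Gamma^\alpha u_a(t)=\sum_{n\le m+1}\int k_n(s)W(s)H_n(t-s)\,ds,
\ee
where $k_n=\vartheta(s/2T)-\vartheta(8s/T)$ for $n\le m-3$, and $k_n=\mathbf 1_{s>0}\vartheta(s/2T)$ for $n\ge m-2$.

Write $k_n=k_n^\flat+k_n^\sharp$ with $\widehat{k_n^\flat}(\sigma)=\vartheta(4|\sigma|/\kappa)\hat k_n(\sigma)$. For $j\le3$ and $i=0,1$,
\begin{align*}
|(\sigma\p_\sigma)^j\widehat{k_n^\flat}|&\lesssim T\langle T\sigma\rangle^{-2},&\int\langle s\rangle^i|(s\p_s)^jk_n^\sharp|\,ds&\lesssim T^{-10}&&(n\le m-3),\\
|(\sigma\p_\sigma)^j\widehat{k_n^\flat}|&\lesssim T\langle T\sigma\rangle^{-1},&\int\langle s\rangle^i|(s\p_s)^jk_n^\sharp|\,ds&\lesssim\kappa^{-1-i}&&(n\ge m-2).
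\end{align*}
For the last bound, note that $k_n-\mathbf 1_{s>0}$ is smooth on the scale $T$. The high frequency part of $\mathbf 1_{s>0}$ is $\Theta(\kappa s)$, where $\Theta$ is rapidly decreasing and smooth apart from a jump at $0$.

Let $\mathcal E$ be the contribution of the $k_n^\sharp$ to \eqref{duh}. Applying $S$ to an integral in \eqref{duh} gives two integrals of the same form, one with $s\p_sk_n$ and one with $(S+1)H_n$. By Minkowski's inequality, \eqref{E2} and \eqref{E3}, the norms in \eqref{rem} are $O(\ep_0\kappa^{-1}T^{-1/2+\delta})$ and $O(\ep_0\kappa^{-2}T^{-3/2+\delta})$. This proves \eqref{rem}.

The contribution of $k_n^\flat$ is $\sum_\pm\nu_a^\pm(D)\phi_n^\pm$, where
\[
\widehat{\phi_n^\pm}(\zeta)=\tfrac12\widehat{k_n^\flat}(\tau\mp\Lambda_a(\xi))\,\hat H_n(\zeta).
\]
This function is supported in $\mathcal U_{a,n}$. By \eqref{interp}, $\phi_n^\pm$ is a wave of size $O(\ep2^{-(\gamma-\delta)n})$ for $n\le m-3$, and of size $O(\ep mT^{-(\gamma-\delta)})$ for $n\ge m-2$. Let $\phi_{\rm e}^\pm$ be the sum over $n\le2m/3$ and let $\phi_{\rm l}^\pm$ be the rest.
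\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume \eqref{B1} and \eqref{B2}. By Proposition \ref{fourier}, Lemma \ref{split} applies with $\ep=O(\ep_0)$. Lemma \ref{decay} and \eqref{rem} then show that the left side of \eqref{B1} is $O(\ep_0)$; for bounded $t$ use \eqref{E1} and Sobolev embedding. If $C_1$ is large, both assumptions therefore hold with $\ep_1/2$.

Fix $R$, and solve \eqref{trunc} with data $\theta(f^0,f^1)$, $0\le\theta\le1$. We use the standard local theory (see \cite[Chapter VI]{H}; for systems, the energy identity is given in Section \ref{s3}). A solution remains smooth and rapidly decreasing in $x$ as long as $\p u$ and $\p^2u$ remain small. On compact time intervals it depends continuously on $\theta$ in every weighted Sobolev space. In particular the left sides of \eqref{B1} and \eqref{B2} are continuous in $\theta$. Consider the set of $\theta$ for which the solution is global and satisfies both bounds. It contains $0$, it is closed by the local theory, and it is open by the improvement above. So it contains $1$. The solution of \eqref{trunc} solves \eqref{sys} on $[0,R]$. Letting $R\to\infty$ gives global existence and \eqref{conc}.

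For the global solution, each $G_{a,n}$ agrees with that of a truncated solution, and so satisfies \eqref{interp} with $\ep=O(\ep_0)$. Put
\[
u_a^\infty(t)=\sum_n\int\Lambda_a^{-1}\sin((t-t')\Lambda_a)G_{a,n}(t')\,dt' .
\]
The $n$th term depends only on the restriction of $\hat G_{a,n}$ to $\C_a$. Since $|\xi|^{-5/4}\langle\xi\rangle^{-2}\in L^2$, its space-time gradient is $O(\ep_02^{-(\gamma-\delta)n})$ in $H^N$. For $t\in I$, the terms with $n\le m-3$ agree with those of \eqref{duh}. In the other four terms of \eqref{duh}, the wave part is $O(\ep_0mT^{-(\gamma-\delta)})$ in $L^2_x$, by integrating \eqref{wave} in $\tau$. The part coming from $k_n^\sharp$ is $O(\ep_0\kappa^{-1}T^{-1+\delta})$ in $L^2_x$, by \eqref{E2}. This proves the scattering statement.\qed

\section{Energy estimate and the estimate on hyperplanes}\label{s3}

\subsection{Proof of Proposition \ref{energy}}
Let $U=\Gamma^\alpha u$ with $|\alpha|\le2N-1$, and let $\tilde h=\vartheta(t/R)h(\p u)$. By the chain rule and \eqref{B1},
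\[
\Big|\Box_aU_a-\sum\tilde h^{ij}_{ab}\p_i\p_jU_b\Big|\lesssim\ep_1\langle t\rangle^{-1}|\p\Gamma^{\le2N-1}u|,\qquad|\tilde h|+|\p\tilde h|\lesssim\ep_1\langle t\rangle^{-1}.
\]
Indeed, in each product at most one factor $\p\Gamma^{\alpha'}u$ has $|\alpha'|>N$. Multiply by $2\p_tU_a$ and sum over $a$ and $\alpha$. The symmetry of $h$ gives
\[
\p_te+\nabla\cdot\mathbf j=O(\ep_1\langle t\rangle^{-1}e),\qquad e\simeq|\p\Gamma^{\le2N-1}u|^2,\qquad|\mathbf j|\le C_2e .
\]
The weight $\varpi=1+(|x|-C_2t)_+^{24}$ satisfies $e\,\p_t\varpi^2+\mathbf j\cdot\nabla\varpi^2\le0$. At $t=0$ the weighted energy is controlled by \eqref{data}, with time derivatives computed from the equation. Gronwall's inequality gives
\[
\|\varpi\,\p\Gamma^{\le2N-1}u(t)\|_{L^2}\lesssim\ep_0\langle t\rangle^{C\ep_1}.
\]
This contains \eqref{E1}. Since $\langle x/\langle t\rangle\rangle^{24}\lesssim\varpi$, it also gives \eqref{E2} for $m\geq2$, by the chain rule and \eqref{B1}. For $m\le1$ we need in addition $\Gamma^{\le2N-2}u$ itself for $t\le4$, which we bound by integrating in time.

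For $m\le1$, \eqref{E3} follows from \eqref{E2}. For $m\ge2$, let $V=\p\Gamma^{\alpha}u$ with $|\alpha|\le N$. For $t\simeq2^m$, $t\le2R$, we have $|V|\lesssim\ep_12^{-m}$, and $|\p^{\le4}V|\lesssim\ep_02^{\delta m}$ by \eqref{E1}. Interpolation on unit cubes gives $|\p^{\le2}V|\lesssim\ep_12^{-m/2+\delta m}$. Every term of $\Gamma^{\le N}G_{a,m}$ or of its gradient has one factor of the form $V$ and another of the form $\p^{\le2}V$. This proves \eqref{E3}.\qed

\subsection{An $L^2$ estimate near hyperplanes}
For $0<|\zeta|\le T$ and $E\subset\Sigma_a$ define
\[
\|f\|_\zeta^2=\int\langle\zeta\cdot X\rangle^{-2}|f|^2\,dX,\qquad J(E)=\int_E\frac{dz}{|\ell_\zeta(z)|+T^{-1}} .
\]
Lemma \ref{scaling} with Cauchy--Schwarz gives the first of the following bounds, and \eqref{arch} gives the second:
\be\label{prod}
|\widehat{fg}(\zeta)|\lesssim\|S^{\le2}f\|_\zeta\|S^{\le2}g\|_\zeta,\qquad J(\Sigma_a)\lesssim|\zeta|^{-1}\log T .
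\ee

\begin{lemma}\label{trace}
If $|\hat f|\le\mu^{a,\pm}_{\lambda,\rho}\,\mathbf 1_E(v_a^\pm)$, then $\|f\|_\zeta^2\lesssim\lambda^3J(E)$.
\end{lemma}
\begin{proof}
Write $\mu=\mu^{a,\pm}_{\lambda,\rho}$. Since $\langle s\rangle^{-2}=\frac12\int e^{-|r|+irs}dr$, Plancherel's theorem gives
\[
\|f\|_\zeta^2\lesssim\int|\hat f(\zeta')|\int e^{-|r|}\mu(\zeta'+r\zeta)\,dr\,d\zeta' .
\]
Fix $\zeta'$ in the support of $\mu$ and let $\ell=\ell_\zeta(v_a^\pm(\xi'))$. We claim that the set of $r$ with $\mu(\zeta'+r\zeta)\neq0$ has measure $O(\rho/|\ell|)$. The inner integral is then $O((|\ell|+\rho)^{-1})$, and the lemma follows by integrating in $\tau'$ and using polar coordinates in $\xi'$.

If $\rho\ge\lambda$, the support of $\mu$ has diameter $O(\rho)$, and the claim follows from $|\ell|\lesssim|\zeta|$. If $\rho<\lambda$, let $\zeta_0'=(\pm\Lambda_a(\xi'),\xi')$. For the $r$ in question,
\[
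P(r):=g_a(\zeta_0'+r\zeta)=\pm2r\Lambda_a(\xi')\ell+r^2g_a(\zeta)=O(\rho\lambda).
\]
Any polynomial $P=2p_1r+p_2r^2$ satisfies $|\{|P|\le s\}|\lesssim s/|p_1|$. Indeed, if $|p_2|s\le p_1^2/2$, then $(P')^2=4p_1^2+4p_2P\ge2p_1^2$ on this set. Otherwise its measure is $O((s/|p_2|)^{1/2})=O(s/|p_1|)$. As $|p_1|\simeq\lambda|\ell|$, the claim follows.
\end{proof}

Let $\phi$ be a wave of size $K$. Split each $\widehat{S^j\phi}$ in proportion to the terms of \eqref{wave}, and sum $\lambda^{1/4}\langle\lambda\rangle^{-1}$. Lemma \ref{trace} and Plancherel's theorem give
\be\label{wtrace}
\|\p^{\le1}S^{\le2}\phi\|_\zeta\lesssim K|\zeta|^{-1/2}(\log T)^{1/2},\qquad\|\p^{\le1}S^{\le2}\phi\|_{L^2_{t,x}}\lesssim KT^{1/2}.
\ee
If $\hat\phi$ vanishes for $L^{-1}\le|\xi|\le L$, where $L\geq1$, the first bound improves by a factor $L^{-1/4}$.

\begin{lemma}\label{conv}
Let $\mu'=\mu^{b,\pm}_{\lambda',\rho'}$ and $\mu''=\mu^{c,\pm}_{\lambda'',\rho''}$, with independent signs, and let $E\subset\Sigma_b$. Then
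\[
\big((\mu'\mathbf 1_E(v_b^\pm))*\mu''\big)(\zeta)\lesssim(\lambda'\lambda'')^{3/2}J(E)^{1/2}J(\Sigma_c)^{1/2}.
\]
\end{lemma}
\begin{proof}
In $\mu'$ and $\mu''$, replace the sharp cutoffs in $|\xi|/\lambda$ and $(\tau\mp\Lambda)/\rho$ by smooth compactly supported majorants. Keep the factor $\mathbf 1_E$, which is homogeneous of degree zero. We obtain nonnegative functions $\hat f,\hat g$, and the convolution is at most $(2\pi)^4\widehat{fg}(\zeta)$. The functions $\widehat{S^{\le2}f}$ and $\widehat{S^{\le2}g}$ are dominated by a bounded number of functions of the type in Lemma \ref{trace}. Now apply \eqref{prod}.
\end{proof}

\section{The $L^\infty_\zeta$ estimate of the nonlinearity}\label{s4}

This section proves Proposition \ref{fourier}. Fix $|\alpha|\le N$, $T=2^m$ and $\zeta\in\mathcal U_{a,m}$. We must show that
\be\label{goal}
|\xi|^{5/4}\big|\widehat{\Gamma^\alpha G_{a,m}}(\zeta)\big|\lesssim\ep_0T^{-\gamma}.
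\ee
By \eqref{crude}, the left side is $O(\ep_0T^2\langle\zeta\rangle^{4-N})$. So we may assume that $T$ is large and $|\zeta|\le T^\delta$. Put $L=T^\beta$. In expressions $L^C$, the constant $C$ depends only on the system, and not on $\beta$.

\subsection{The terms that need no null structure}
By Lemma \ref{split} and \eqref{wtrace},
\[
\|\mathbf 1_I\,\p\Gamma^{\le N}u\|_\zeta\lesssim\ep_1(1+|\zeta|^{-1/2})\log T .
\]
Let $\mathcal K$ be the part of $\Gamma^\alpha G_{a,m}$ that comes from terms of order at least three. It is supported in $t\in I$, $t\le2R$, and $|S^{\le2}\mathcal K|\lesssim|\p\Gamma^{\le N}u|^2|\p\Gamma^{\le N+3}u|$. Apply Lemma \ref{scaling}. Estimate one factor by \eqref{B1}, one in $\|\cdot\|_\zeta$, and the last in $L^2_{t,x}$ by \eqref{E1}. This gives $|\xi|^{5/4}|\hat{\mathcal K}(\zeta)|\lesssim\ep_1^2T^{-1/4}$.

The quadratic part is a finite linear combination of terms
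\[
\chi(t)\,B(\Gamma^{\alpha'}u_b,\Gamma^{\alpha''}u_c),\qquad|\alpha'|,|\alpha''|\le N .
\]
Here $\chi$ is supported in $I$, $|\chi^{(j)}|\lesssim T^{-j}$, and $B$ is the homogeneous component of $B^a_{bc}$ of degree two or three. Since $\mathcal R^a_{bc}$ is invariant under dilations, the symbol $q$ of $B$ vanishes on it. Write $B(\phi,\psi)=\tilde B(\p\phi,\p\psi)$, where $\tilde B$ contains at most one derivative, and insert the decomposition of Lemma \ref{split} in both arguments. By \eqref{prod}, \eqref{rem} and \eqref{wtrace}, the terms containing a remainder $\mathcal E$ contribute $O(\ep_1^2T^{-1/4})$ to \eqref{goal}.

We are left with
\[
\mathcal I=\mathcal F\big[\chi\,\tilde B(\nu_b(D)\phi,\nu_c(D)\psi)\big](\zeta),
\]
where $\phi,\psi$ are early or late waves, of sizes $K_\phi,K_\psi$. Their two signs are fixed and omitted from now on. We write $\tau_b=\pm\Lambda_b$ and $\tau_c=\pm\Lambda_c$ with those signs, so that $v_b=-\nabla\tau_b$ and $v_c=-\nabla\tau_c$. By \eqref{prod} and \eqref{wtrace},
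\be\label{crit}
|\xi|^{5/4}|\mathcal I|\lesssim K_\phi K_\psi|\xi|^{1/4}\log T .
\ee
If both waves are late, this is $O(\ep_1^2T^{\delta-4(\gamma-\delta)/3})$, which suffices. It also suffices if $|\xi|\le L^{-1}$, because $L^{-1/4}=T^{-2\gamma}$. By the improvement of \eqref{wtrace}, we may likewise multiply both $\hat\phi$ and $\hat\psi$ by the cutoff $\vartheta(|\cdot|/L)-\vartheta(2L|\cdot|)$ in the spatial frequency.

The set $\mathcal R^a_{bc}$ is symmetric under exchange of the two inputs. We may therefore assume that $\psi$ is early, that $L^{-1}\le|\xi|\le L$, and that both inputs have spatial frequencies between $(2L)^{-1}$ and $2L$.

\subsection{Localization of the early wave}
Write $\psi=\psi_1+\psi_2$, where
\[
\hat\psi_1(\zeta'')=\vartheta\big(|\ell_\zeta(v_c(\xi''))|/\kappa\big)\hat\psi(\zeta'').
\]
The cutoff is homogeneous of degree zero, so both parts are waves of size $O(\ep_1)$. We show that $\psi_2$ contributes $O(\ep_1^2T^{-1/4})$ to \eqref{goal}.

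Apply Lemma \ref{scaling}. By the $L^2$ bound in \eqref{wtrace}, the region $|\zeta\cdot X|\ge\kappa T/16$ contributes $O(\ep_1^2(\kappa T)^{-2}T)$ to $\mathcal I$. Let $\Omega=\{t\in I,\ |\zeta\cdot X|\le\kappa T/16\}$. By the same $L^2$ bound for $\phi$, it is enough to prove
\be\label{far}
\|\p^{\le1}S^{\le2}\nu_c(D)\psi_2\|_{L^2(\Omega)}\lesssim\ep_0T^{-1}.
\ee

By \eqref{early}, the function in \eqref{far} is a sum of $O(m)$ terms
\[
\int k(t-t')\,e^{i(t-t')\tau_c(D)}\,\mathfrak b(D)H_n(t')\,dt',\qquad n\le2m/3 .
\]
Here $k$ is bounded and $H_n$ is a combination of the $\Gamma^{\le N+3}G_{c,n}$. The symbol $\mathfrak b$ is supported where $(2L)^{-1}\le|\xi''|\le2L$ and $|\ell_\zeta(v_c)|\ge\kappa$, and $|\nabla^j\mathfrak b|\lesssim(L^2/\kappa)^j$.

By \eqref{E2}, the part of $H_n$ in $|x'|\ge T^{3/4}$ is $O(\ep_0T^{-2+\delta})$ in $L^1_tL^2_x$, which is acceptable. For the other part, let $X\in\Omega$, let $X'$ be a point of its support, and put $(s,y)=X-X'$. Then $T/4\le s\le2T$ and $|\zeta\cdot(s,y)|\le\kappa T/8$. The kernel at $(s,y)$ is an oscillatory integral with phase $y\cdot\xi''+s\tau_c(\xi'')$, whose gradient is $y-sv_c$. The identity
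\[
\xi\cdot(y-sv_c)=\zeta\cdot(s,y)-s\,\ell_\zeta(v_c)
\]
shows that $|y-sv_c|\gtrsim\kappa L^{-1}(T+|y|)$ on the support of $\mathfrak b$. Each integration by parts in $\xi''$ gains $L^3\kappa^{-2}(T+|y|)^{-1}\le(T+|y|)^{-1/2}$. The kernel is therefore $O((T+|y|)^{-100})$, and \eqref{far} follows.

\subsection{The resonant integral}
It remains to treat $\psi_1$. Multiplication by $\chi$ is convolution in $\tau$ with $\hat\chi/2\pi$. We have $\|\hat\chi\|_{L^1}\lesssim1$ and $\int_{|\sigma|>\kappa}|\hat\chi|\,d\sigma\lesssim T^{-10}$. By \eqref{wtrace}, the product inside $\mathcal I$ is $O(\ep_1^2T)$ in $L^1$. So we may remove $\chi$ at the cost of shifting $\tau$ by at most $\kappa$.

Let $\tilde q(\zeta',\zeta'')$ be the symbol of $(\phi,\psi)\mapsto\tilde B(\nu_b(D)\phi,\nu_c(D)\psi)$. Put $\zeta_0'=(\tau_b(\xi'),\xi')$ and $\zeta_0''=(\tau_c(\xi''),\xi'')$. On the supports of the two waves,
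\be\label{symb}
|\tilde q|\lesssim L,\qquad\tilde q(\zeta',\zeta'')=-\frac{q(\zeta_0',\zeta_0'')}{\tau_b(\xi')\tau_c(\xi'')}+O(\kappa).
\ee
After inserting the majorants \eqref{wave}, we need only the following estimate.

\begin{proposition}\label{resint}
There are $C,\eta>0$, depending only on the system, such that the following holds if $\beta$ is small and $T$ is large. Suppose that $L^{-1}\le|\xi|\le L$ and $||\tau|-\Lambda_a(\xi)|\le2\kappa$. Let $\mu',\mu''$ be as in Lemma \ref{conv}, with $\lambda',\lambda''\in[(4L)^{-1},2L]$ and $\rho',\rho''\in[T^{-1},\kappa]$. Then, with $\zeta'=\zeta-\zeta''$,
\be\label{RI}
\int|\tilde q(\zeta',\zeta'')|\,\mu'(\zeta')\,\mu''(\zeta'')\,\mathbf 1\{|\ell_\zeta(v_c(\xi''))|\le3\kappa\}\,d\zeta''\lesssim L^CT^{-\eta}.
\ee
\end{proposition}

Given this, $\psi_1$ contributes $O(\ep_1^2L^CT^{-\eta})$ to \eqref{goal}. We fix $\beta$ so small that $L^CT^{-\eta}\le T^{-\beta}$. As $\ep_1^2\le\ep_0$, Proposition \ref{fourier} follows.

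\begin{proof}[Proof of Proposition \ref{resint}]
Write $v_b=v_b(\xi')$, $v_c=v_c(\xi'')$ and $p=\kappa^{1/8}$. We divide the integral according to the size of $v_b-v_c$.

\smallskip
$\bullet$ \emph{The region $|v_b-v_c|\ge p$.} Let $\rho=\max(\rho',\rho'')$ and
\[
\Phi(\xi'')=\tau-\tau_b(\xi-\xi'')-\tau_c(\xi''),\qquad\text{so that}\quad\nabla\Phi=v_c-v_b,\quad|\nabla^2\Phi|\lesssim L .
\]
After integrating in $\tau''$, this region contributes $O(L\rho^{-1}|Z|)$. Here $Z$ is the set of $\xi''$ in the given frequency range with
\[
|\Phi|\le2\rho,\qquad|\ell_\zeta(v_c)|\le3\kappa,\qquad|\nabla\Phi|\ge p .
\]
Suppose that a cube of side $r\le L^C\kappa^{1/4}$ meets $Z$. For small $\beta$, one partial derivative of $\Phi$ has size $\gtrsim p$ throughout the cube. The cube therefore contains a part of $Z$ of measure $O(r^2\rho/p)$. We shall cover $Z$ by such cubes with $\sum r^2\lesssim L^C\kappa^{1/4}$. This bounds the contribution by $L^C\kappa^{1/8}$.

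Put $\nu=\nu_c(\xi'')$, so that $\zeta_0''=\tau_c(\xi'')\nu$, and note that $|\tau|\gtrsim L^{-1}$. If $|\zeta-\tau\nu|\le\kappa^{1/4}$, then $\xi''$ lies within $O(L^2\kappa^{1/4})$ of the line $\R\xi$. This part of $Z$ is covered by $O(L/r)$ cubes of side $r=L^2\kappa^{1/4}$.

Cover the rest of $Z$ by cubes from a grid of side $\kappa$. Throughout the cubes used,
\be\label{thick}
|\Phi|+|\ell_\zeta(v_c)|\lesssim L^C\kappa,\qquad|\zeta-\tau\nu|\ge\kappa^{1/4}/2 .
\ee
By \eqref{arch}, the directions of $\xi''$ allowed by \eqref{thick} have measure $O(L^C\kappa)$. Fix such a direction and consider the polynomial $P(s)=g_b(\zeta-s\nu)$, of degree at most two. The covector $\zeta-\tau\nu$ has zero time component, so
\[
|P(\tau)|\simeq|\zeta-\tau\nu|^2\gtrsim\kappa^{1/2}.
\]
On the other hand, $|P(\tau_c(\xi''))|\lesssim L|\Phi|\lesssim L^C\kappa$. Both arguments lie in an interval of length $O(L)$. The sublevel estimate for quadratic polynomials confines $\tau_c(\xi'')$ to a set of measure $O(L^C\kappa^{1/4})$. So the cubes have total volume $O(L^C\kappa^{5/4})$, and $\sum r^2\lesssim L^C\kappa^{1/4}$, as required.

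\smallskip
$\bullet$ \emph{The region $|v_b-v_c|\le p$.} Let $Y(z)=|z|_c^2-1$. In this region $v_b$ belongs to
\[
E=\{z\in\Sigma_b:|\ell_\zeta(z)|\le CLp,\ |Y(z)|\le Cp\}.
\]
Slice $\Sigma_b$ by the planes $\ell_\zeta=y$. After a linear map taking $\Sigma_b$ to the unit sphere, the slices are circles with an angular coordinate $\varphi$, and $dz\simeq|\xi|^{-1}dy\,d\varphi$. On each slice $Y$ is a trigonometric polynomial of degree at most two.

Suppose first that $\max|Y|\ge p^{1/2}$ on every nonempty slice with $|y|\le CLp$. On such a slice, the angles with $|Y|\le Cp$ have measure $O((p/p^{1/2})^{1/4})$. Hence $J(E)\lesssim Lp^{1/8}\log T$. By Lemma \ref{conv} and \eqref{symb}, the region contributes $O(L^Cp^{1/16}\log T)$.

Otherwise there is $y$ with $|y|\le CLp$ such that, for $e=(\tau-y,\xi)/|(\tau-y,\xi)|$,
\be\label{slice}
\Pi_e\cap\Sigma_b\ne\emptyset,\qquad\mathcal D(e):=\max_{\Pi_e\cap\Sigma_b}|Y|\le p^{1/2}.
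\ee
Here we use the null condition, through the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}: if $\mathfrak f,\mathfrak d$ are continuous semialgebraic functions on a compact semialgebraic set, and $\mathfrak f=0$ wherever $\mathfrak d=0$, then $|\mathfrak f|\le C|\mathfrak d|^{\eta_1}$ for some $C,\eta_1>0$.

Take the set of $(s',s'',\nu',\nu'',e)$ such that $|s'|,|s''|\le1$, the covectors $\nu'\in\C_b$ and $\nu''\in\C_c$ have time component $1$, $|e|=1$, and $\Pi_e\cap\Sigma_b\ne\emptyset$. With $\omega=s'\nu'+s''\nu''$, put
\[
\mathfrak f=|\omega|\,|q(s'\nu',s''\nu'')|,\qquad\mathfrak d=|g_a(\omega)|+|v_b(\nu')-v_c(\nu'')|+|\omega\wedge e|+\mathcal D(e).
\]
Both functions are semialgebraic. They are continuous, because nonempty plane sections of an ellipsoid vary continuously. If $\omega$, $s'$ or $s''$ vanishes, then $\mathfrak f=0$. If none vanishes and $\mathfrak d=0$, then $(s'\nu',s''\nu'')\in\mathcal R^a_{bc}$ by Lemma \ref{geom}, and again $\mathfrak f=0$. So the inequality applies, with constants depending only on the system.

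Apply it with $(s'\nu',s''\nu'')=(\zeta_0',\zeta_0'')/(CL)$ and with $e$ from \eqref{slice}. Since $\zeta_0'+\zeta_0''=\zeta+O(\kappa)$, we have $\mathfrak d\lesssim L^Cp^{1/2}$ and $|\omega|\gtrsim L^{-2}$. By homogeneity of $q$ and \eqref{symb},
\[
|\tilde q(\zeta',\zeta'')|\lesssim L^Cp^{\eta_1/2}+\kappa
\]
throughout the region. Lemma \ref{conv} with $E=\Sigma_b$ now bounds its contribution by $L^C(p^{\eta_1/2}+\kappa)\log T$. This proves \eqref{RI}.
\end{proof}

\section{Blow-up and loss of decay}\label{s5}

The operator $n^2-\nabla\cdot A_a\nabla$ has the positive Green function
\[
\mathcal G_{a,n}(x)=\frac{e^{-n|x|_a}}{4\pi(\det A_a)^{1/2}|x|_a}.
\]
If $\Lambda_a(\xi)=1$, the boundary of a half-space $\{\xi\cdot x>t+C\}$ is null for $\Box_a$. Suppose this holds for every component of a semilinear system. Then the energy inequality shows that a solution in the part $t\geq0$ of the half-space is determined by its data there.

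\subsection{Proof of Theorem \ref{blow}}
If $\det(A_1-A_2)\ne0$, the sets $\mathcal R^a_{12}$ are empty by Lemma \ref{geom}, and Theorem \ref{main} applies. Otherwise a linear change of $x=(x_1,x')$ gives $A_1=I$ and $A_2=\operatorname{diag}(1,c_1^2,c_2^2)$.

\smallskip
$\bullet$ \emph{A positive series.} Fix a smooth $\mathfrak b\ge0$, not identically zero, supported in the unit ball. Define positive functions
\be\label{rec}
\phi_{a,1}=\mathcal G_{a,1}*\mathfrak b,\qquad\phi_{a,n}=\mathcal G_{a,n}*\sum_{j=1}^{n-1}j(n-j)\,\phi_{1,j}\,\phi_{2,n-j}.
\ee
Then $U_a=\sum_{n\ge1}z^ne^{nt}\phi_{a,n}$ formally solves $\Box_aU_a=\p_tU_1\p_tU_2+ze^t\mathfrak b$.

To prove convergence, let $\|\phi\|_k=\sup_xe^{\sigma|x|}|\nabla^{\le k}\phi|$ for a small $\sigma>0$. We have $\int e^{\sigma|x|}\mathcal G_{a,n}\lesssim n^{-2}$ and $\int e^{\sigma|x|}|\nabla\mathcal G_{a,n}|\lesssim n^{-1}$. The numbers $d_n=n\max_a\|\phi_{a,n}\|_0$ thus satisfy $d_n\lesssim\sum_jd_jd_{n-j}$. Comparison with the Catalan numbers gives $d_n\le z_0^{-n}$ for some $z_0>0$. Placing one derivative on $\mathcal G_{a,n}$ and inducting on $k$, we get $\|\phi_{a,n}\|_k\le C_kn^{C_k}z_0^{-n}$. So for $|z|e^t<z_0$ the series and its time derivatives converge in the Schwartz space. The data of $U$ at $t=0$ are holomorphic in $z$ and of size $O(|z|)$. Let $u^z$ be the solution of \eqref{model} with these data.

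\smallskip
$\bullet$ \emph{A lower bound.} We use an iteration in the manner of John \cite{J79}, with the slicing device of \cite{AKT}. Put $\psi_{a,n}=e^{nx_1}\phi_{a,n}$ and $l_k=3-2^{1-k}$. We claim that there is $c_*>0$ such that, for $n=2^k$,
\be\label{low}
\psi_{a,n}(x)\ge D_k\,\frac{(\log x_1-l_k)^{n-1}}{x_1}\quad\text{if }\log x_1\ge l_k,\ |x'|^2\le x_1/n,\qquad D_k\ge c_*^{\,n}.
\ee
For $x_1>0$ we have
\be\label{ker}
e^{nx_1}\mathcal G_{a,n}(x)\gtrsim|x|^{-1}\exp(-Cn|x'|^2/x_1).
\ee
This gives the case $k=0$.

Assume the bound for $n=2^k$, and let $\log x_1\ge l_{k+1}$ and $|x'|^2\le x_1/(2n)$. In the formula \eqref{rec} for $\phi_{a,2n}$ keep only the term $j=n$, and integrate only over
\[
l_k\le\log y_1\le\log x_1-1/n,\qquad|y'-x'y_1/x_1|^2\le y_1/(100n^2).
\]
On this set $|y'|^2\le y_1/n$ and $x_1-y_1\ge x_1/(2n)$. It follows that $|x'-y'|^2\le2(x_1-y_1)/n$. By \eqref{ker}, the kernel at $x-y$ is $\gtrsim1/x_1$. Therefore
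\[
\psi_{a,2n}(x)\gtrsim\frac{D_k^2}{x_1}\int(\log y_1-l_k)^{2n-2}\,\frac{dy_1}{y_1}=\frac{D_k^2}{2n-1}\,\frac{(\log x_1-l_{k+1})^{2n-1}}{x_1}.
\]
We may take $D_{k+1}=C^{-1}2^{-k}D_k^2$. Then $2^{-k}\log D_k$ is bounded below, which proves \eqref{low}.

\smallskip
$\bullet$ \emph{Conclusion.} Let $0<\ep<z_0$. Suppose that $u^z$ exists on $[0,T]$ for every $z\in[0,\ep]$. The Duhamel equation is polynomial on the space $C([0,T];H^4)\cap C^1([0,T];H^3)$, and its linearization is an invertible Volterra operator. By the holomorphic implicit function theorem,
\[
w(z)=u_1^z(T,(T+2,0,0))
\]
extends holomorphically to a neighborhood of $[0,\ep]$. For $|z|<z_0e^{-T}$ we have $u^z=U$ in $\{x_1>t+1,\ 0\le t\le T\}$, since $\mathfrak b$ vanishes there. So the Taylor series of $w$ at $0$ is
\[
\sum_nz^ne^{-2n}\psi_{1,n}(T+2,0,0).
\]
By Pringsheim's theorem, a power series with nonnegative coefficients is singular at the positive point of its circle of convergence. Hence this series converges at $z=\ep$. By \eqref{low}, this forces $c_*e^{-2}\ep\,(\log(T+2)-3)\le1$.

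Consequently, for every small $\ep$ there is $z\in(0,\ep]$ such that $u^z$ blows up before time $e^{C/\ep}\le e^{C/z}$.\qed

\subsection{Proof of Theorem \ref{loss}}
After rescaling and relabeling, write $\zeta=(1,-\xi)$. Then $\Lambda_a(\xi)=1$ for $a=1,2,3$. Let $v=A_1\xi=A_2\xi$, and let $\theta=\theta(y)$ be the angle between $y$ and $v$. For $a=1,2$ we have $|y|_a-\xi\cdot y\simeq|y|\theta^2$.

For $a=1,2$, let $U_a=e^t\phi_a(x)$, where $\phi_a$ is smooth and equals $e^{-|x|_a}/|x|_a$ for $|x|\ge1$. Put
\[
F=e^{-2t}Q(\p U_1,\p U_2),\qquad U_3=e^{2t}\,\mathcal G_{3,2}*F .
\]
These functions are Schwartz in $x$ and solve the system for $|x|\ge1$. So the solution $u$ with the same data equals $U$ in $\{\xi\cdot x>t+|\xi|,\ t\geq0\}$.

For $|y|\ge1$ and $a=1,2$ we have $\p U_a=U_a\,(\zeta+O(\theta+|y|^{-1}))$. Hence
\[
e^{2\xi\cdot y}F(y)=Q(\zeta,\zeta)\,V(y)+O\big(|y|^{-5/2}e^{-c_*|y|\theta^2}\big),\qquad V=e^{2\xi\cdot y}\phi_1\phi_2>0 ,
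\]
for some $c_*>0$. Each large dyadic shell contributes an amount $\simeq1$ to $\int V$, so this integral diverges. The error term is integrable.

Take $x=rA_3\xi$ and $t=r-|\xi|-1$, with $r\to\infty$. Up to a positive constant independent of $r$,
\[
r\,\p_tu_3(t,x)=\int K_r(y)\,e^{2\xi\cdot y}F(y)\,dy,\qquad K_r(y)=\frac{r}{|x-y|_3}\,e^{-2(|x-y|_3-\xi\cdot(x-y))}.
\]
We have $0\le K_r\le r/|x-y|_3$, and $K_r\to1$ pointwise. By Fatou's lemma, $\int_{|y|\ge1}K_rV\to\infty$.

The other contributions stay bounded. This is clear where $|x-y|_3\ge r/2$, since there $K_r\le2$. On the remaining set $|y|\simeq r$, and Cauchy--Schwarz bounds the error by
\[
r^{-3/2}\,\big\||x-y|^{-1}\big\|_{L^2(|y|\lesssim r)}\,\big\|e^{-c_*|y|\theta^2}\big\|_{L^2(|y|\simeq r)}\lesssim r^{-3/2}\cdot r^{1/2}\cdot r=1 .
\]
Thus $t|\p_tu_3(t,x)|\to\infty$. Finally, $(\ep u_1,\ep u_2,\ep^2u_3)$ is also a solution, so the data can be made arbitrarily small.\qed

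\begin{thebibliography}{99}
\bibitem{AKT} R. Agemi, Y. Kurokawa and H. Takamura, Critical curve for $p$-$q$ systems of nonlinear wave equations in three space dimensions, \emph{J. Differential Equations} 167 (2000), 87--133.
\bibitem{A} J. Anderson, Global stability for a nonlinear system of anisotropic wave equations, arXiv:2104.11001.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{Ch} D. Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, \emph{Comm. Pure Appl. Math.} 39 (1986), 267--282.
\bibitem{FK} D. Foschi and S. Klainerman, Bilinear space-time estimates for homogeneous wave equations, \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000), 211--274.
\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, Global solutions for 3D quadratic Schr\"odinger equations, \emph{Int. Math. Res. Not.} (2009), 414--432.
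\bibitem{H} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.
\bibitem{J79} F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, \emph{Manuscripta Math.} 28 (1979), 235--268.
\bibitem{J81} F. John, Blow-up for quasi-linear wave equations in three space dimensions, \emph{Comm. Pure Appl. Math.} 34 (1981), 29--51.
\bibitem{K86} S. Klainerman, The null condition and global existence to nonlinear wave equations, \emph{Lectures in Appl. Math.} 23 (1986), 293--326.
\bibitem{KS} S. Klainerman and T. Sideris, On almost global existence for nonrelativistic wave equations in 3D, \emph{Comm. Pure Appl. Math.} 49 (1996), 307--321.
\bibitem{KW} S. Klainerman and X. Wang, Decay estimates of wave equations in un-isotropic media, arXiv:2508.12049.
\bibitem{Li} O. Liess, Decay estimates for the solutions of the system of crystal optics, \emph{Asymptotic Anal.} 4 (1991), 61--95.
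\bibitem{LR} H. Lindblad and I. Rodnianski, The weak null condition for Einstein's equations, \emph{C. R. Math. Acad. Sci. Paris} 336 (2003), 901--906.
\bibitem{PS} F. Pusateri and J. Shatah, Space-time resonances and the null condition for first-order systems of wave equations, \emph{Comm. Pure Appl. Math.} 66 (2013), 1495--1540.
\bibitem{ST} T. Sideris and S.-Y. Tu, Global existence for systems of nonlinear wave equations in 3D with multiple speeds, \emph{SIAM J. Math. Anal.} 33 (2001), 477--488.
\bibitem{W} X. Wang, Global solution of 3D anisotropic wave equations with the same speed in one direction, arXiv:2303.03973.
\bibitem{Y} K. Yokoyama, Global existence of classical solutions to systems of wave equations with critical nonlinearity in three space dimensions, \emph{J. Math. Soc. Japan} 52 (2000), 609--632.
\end{thebibliography}
\end{document}
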